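\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\tg}{\mathbf{t}}
\DeclareMathOperator{\erf}{erf}

\begin{document}

\title[High orders of the Weyl series]{High orders of the Weyl series and\\ the conjectures of Berry and Howls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Berry and Howls conjectured in 1994 that the Weyl series of a planar billiard diverges factorially, under the control of a periodic orbit. We obtain an exact integral representation of its coefficients by deforming the multiple reflection expansion as far as its adjacent saddles. For every analytic domain of positive curvature, we deduce that the series diverges factorially and that the first singularity of its Borel transform on the positive axis lies at twice the minimal width, even when shorter periodic orbits exist. In particular, the heat invariants determine the minimal width. For all domains in an analytic neighbourhood of the disc, we also prove the conjectured asymptotics of the late coefficients and the error function law for the optimally truncated remainder. Factorial divergence is shown to be typical among non-convex analytic domains as well.
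\end{abstract}
\maketitle

\section{Introduction and main results}

Let $\Omega\subset\mathbb{R}^2$ be bounded by an analytic Jordan curve, and let $\lambda_j$ be its Dirichlet eigenvalues. As $s\to\infty$ in any closed subsector of $|\arg s|<\frac{\pi}{4}$, the regularised trace of the resolvent has the classical expansion
\begin{equation}\label{weyl}
g(s)=\int_0^{+\infty}e^{-s^2t}\bigg(\sum_j e^{-\lambda_jt}-\frac{|\Omega|}{4\pi t}\bigg)dt\sim\sum_{r=1}^\infty\frac{c_r}{s^r},
\end{equation}
called the Weyl series (see \cite{SW,BH}). The numbers $c_r/\Gamma(r/2)$ are the heat invariants of $\Omega$. With $\kappa$ denoting the curvature, the series begins with
\[
c_1=-\frac{|\partial\Omega|}{8},\qquad c_2=\frac16,\qquad c_3=\frac1{512}\int_{\partial\Omega}\kappa^2 .
\]
We denote its remainder and its Borel transform by
\[
R_N(s)=g(s)-\sum_{r=1}^{N-1}\frac{c_r}{s^r},\qquad B(\tau)=\sum_{r=1}^\infty\frac{c_r\tau^{r-1}}{(r-1)!},
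\]
and we say that it \emph{diverges factorially} if $0<\limsup(|c_r|/r!)^{1/r}<\infty$.

On the basis of formal arguments and numerical tests, Berry and Howls \cite{BH} made three conjectures.
\begin{itemize}
\item[(a)] The series diverges factorially, at a rate set by the shortest accessible periodic orbit, real or complex.
\item[(b)] When that orbit has two bounces, it is the first saddle of the chord length that is met on ascending from the chords of length zero.
\item[(c)] The orbit contributes an exponential to the optimally truncated remainder, and the multiplier of this exponential varies like an error function across the Stokes line $\arg s=0$.
\end{itemize}
Howls and Trasler \cite{HT} studied the analogous questions for balls, and Trav\v{e}nec and \v{S}amaj \cite{TS} for the heat content. Van den Berg, Gilkey and Kirsten \cite{BGK} showed that heat invariants can grow arbitrarily fast in the smooth category and gave universal upper bounds in the analytic one. Li, Li and Tang \cite{LLT} proved local Gevrey estimates for heat kernels of analytic manifolds. We know of no earlier proof of the divergence of \eqref{weyl}, or of any of (a)--(c), for an open set of domains.

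Our approach comes from the treatment of the incomplete gamma function by Nemes \cite{Nemes}, which rests on the method of Howls \cite{Howls}. There, a path issuing from an endpoint is turned with the large parameter until it meets an adjacent saddle. The coefficients then appear as exact moments of the contribution of that saddle, and error bounds, late terms and the Stokes phenomenon all follow from this one representation. We carry out this programme for the multiple reflection expansion of Balian and Bloch \cite{BB}, in which $g$ is a sum of integrals over inscribed polygons (see \cite{Zelditch} for its rigorous use near a periodic orbit). The polygons of perimeter zero play the part of the endpoint.

We call $\Omega$ an \emph{oval} if, in addition, $\kappa>0$ everywhere. Let $h(\varphi)$ be the support function of an oval and $v=h+h''$ its radius of curvature. Put
\[
w(\varphi)=h(\varphi)+h(\varphi+\pi),\qquad \Lambda=\sqrt{w^2+w'^2},\qquad \ell=2\min w=2\min\Lambda .
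\]
The non-zero critical values of the chord length are those of the width $w$. Hence $\ell$ is the length of the orbit described in (b). By Laplace's method, there are $A>0$ and $\frac12\le\mu\le1$ such that
\begin{equation}\label{Amu}
\frac{1}{2\sqrt{\pi s}}\int_0^\pi\sqrt{v(\varphi)v(\varphi+\pi)\left(v(\varphi)+v(\varphi+\pi)\right)}\,e^{-2s\Lambda(\varphi)}d\varphi\sim As^{-\mu}e^{-\ell s}
\end{equation}
as $s\to\infty$, uniformly for $|\arg s|\le\frac\pi4$. If $w$ is constant, then $\mu=\frac12$. If $w$ attains its minimum $w_0$ at a single non-degenerate point modulo $\pi$, with corresponding radii of curvature $v_1$ and $v_2$, then $\mu=1$ and $A=\frac12\sqrt{w_0v_1v_2/(v_1+v_2-w_0)}$.

The first theorem is the resurgence formula for the coefficients.

\begin{theorem}\label{thm1}
There are $s_0,\gamma>0$, a contour $\mathscr{C}$ consisting of the circle $|u|=s_0$ and four radial rays from it to infinity, and a function $J(u)=\Oh(e^{-\gamma|u|})$ on $\mathscr{C}$, such that
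\begin{equation}\label{res}
c_r=\frac1{2\pi i}\int_{\mathscr{C}}J(u)u^{r-1}du\qquad(r\ge1).
\end{equation}
If $\Omega$ is an oval, the rays can be taken along the coordinate axes, with
\begin{equation}\label{jump}
J(u)\sim2iAu^{-\mu}e^{-\ell u}\qquad\text{as }u\to+\infty .
\end{equation}
\end{theorem}

Our main result proves the divergence in (a), and the selection rule (b), for every oval. It needs no symmetry or non-degeneracy assumption.

\begin{theorem}\label{thm2}
Let $\Omega$ be an oval. Then $B$ continues analytically along $[0,\ell)$ and, as $\tau\to\ell-0$,
\begin{equation}\label{blow}
B(\tau)\sim\frac A\pi\begin{cases}\Gamma(1-\mu)(\ell-\tau)^{\mu-1}&\text{if }\mu<1,\\ -\log(\ell-\tau)&\text{if }\mu=1.\end{cases}
\end{equation}
In particular, the Weyl series diverges factorially, and $\limsup(|c_r|/r!)^{1/r}\ge1/\ell$, with equality if the $c_r$ are eventually of one sign. If $\ell$ is the only singularity of $B$ in $|\tau|\le\ell$, then
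\begin{equation}\label{late}
c_r\sim\frac A\pi\frac{\Gamma(r-\mu)}{\ell^{r-\mu}}\qquad\text{as }r\to+\infty .
\end{equation}
\end{theorem}

Thus a law $c_r\sim\alpha\Gamma(r+\beta)/l^r$ with real $\alpha\ne0$, real $\beta$ and $l>0$ can hold only with $l=\ell$. This need not be the length of the shortest orbit. An oval close to the equilateral triangle of side $1$ has a three-bounce orbit of length close to $\frac32$, because Fagnano's triangle is a strict local minimum of the perimeter. For such an oval $\ell$ is close to $\sqrt3$, so $B$ is regular at the length of the shorter orbit.

Theorem \ref{thm2} also shows that the heat invariants of an oval determine its minimal width. In \cite{BGK} it is asked whether two simply connected analytic domains with the same heat invariants can have different shortest periodic orbits. In a centrally symmetric oval the shortest orbit has length $\ell$ \cite{Ghomi}, so within that class the two lengths must agree.

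Without convexity we have the following.

\begin{theorem}\label{thm3}
For every $\Omega$ there is a constant $C$ such that $|c_N|\le C^NN!$ and $|R_N(s)|\le C^NN!s^{-N}$ for $N\ge1$ and $s\ge C$. Moreover, let $f$ map the unit disc $\mathbb{D}$ conformally onto $\Omega$. Then the Weyl series of $f(z\mathbb{D})$ diverges factorially for all $z\in(0,1]$ outside a set of logarithmic capacity zero.
\end{theorem}

Near the disc, all three conjectures hold in full.

\begin{theorem}\label{thm4}
There is an $\varepsilon>0$ with the following property. Let $\Omega$ be an oval whose support function is holomorphic and satisfies $|h-1|<\varepsilon$ in the strip $|\Im\varphi|<2$. Then \eqref{late} holds. Furthermore, let $s=|s|e^{i\vartheta}\to\infty$ in such a way that $\vartheta\sqrt{|s|}$ and $N-\ell|s|$ stay bounded. Then
\begin{equation}\label{stokes}
R_N(s)=iAs^{-\mu}e^{-\ell s}\left(\erf\left(\vartheta\sqrt{\tfrac12\ell|s|}\right)+o(1)\right).
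\end{equation}
\end{theorem}

For the unit disc, and for an ellipse of small eccentricity with semi-axes $a>b$, formula \eqref{late} reads
\[
c_r\sim\frac{\Gamma\left(r-\frac12\right)}{8\sqrt{2\pi}\,4^{r-2}}\qquad\text{and}\qquad c_r\sim\frac{a^2\,\Gamma(r-1)}{2\pi\sqrt{a^2-b^2}\,(4b)^{r-1}},
\]
respectively. The shift by $\frac12$ in the argument of the gamma function is the one predicted by Berry and Howls (see \cite[Section 1]{TS}).

Some questions remain open. Far from the disc, $B$ may have singularities off the positive axis that are closer than $\ell$, and we do not identify these with complex orbits. We prove (c) only near the disc. For non-convex domains we prove only Theorems \ref{thm1} and \ref{thm3}.

Section \ref{sec2} contains the proof of Theorem \ref{thm1}. Theorems \ref{thm2} and \ref{thm3} are deduced in Section \ref{sec3}. The two parts of Theorem \ref{thm4} are proved in Sections \ref{sec4} and \ref{sec5}. The form of the multiple reflection expansion that we use is derived in Appendix \ref{app}.

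\section{Proof of the resurgence formula}\label{sec2}

The letters $c$ and $C$ denote positive constants that do not depend on $s$ or on the number of vertices of a polygon. Let $X(\varphi)$, $\varphi\in\mathbb{R}/2\pi\mathbb{Z}$, be a regular analytic anti-clockwise parametrisation of $\partial\Omega$. Put $v=|X'|$, and let $\nu$ be the outward normal of length $v$. The scalar product is extended bilinearly to $\mathbb{C}^2$. The signed chord length
\[
\rho(a,b)=(b-a)\left(\frac{X(b)-X(a)}{b-a}\cdot\frac{X(b)-X(a)}{b-a}\right)^{1/2}
\]
is holomorphic in a complex neighbourhood $\mathscr{U}$ of $\{(a,b)\in\mathbb{R}^2:|b-a|\le4\}$, where the second factor does not vanish. By Appendix \ref{app}, for large $s$ with $|\arg s|\le\frac\pi8$,
\begin{equation}\label{poly}
g(s)=\sum_{n=2}^\infty\int_{(\mathbb{R}/2\pi\mathbb{Z})^n}W_n\,d\varphi_1\cdots d\varphi_n,\quad
W_n=\prod_{k=1}^{n-2}D(\varphi_k,\varphi_{k+1})\sum_{j=1}^3P_j(\varphi_{n-1},\varphi_n)Q_j(\varphi_n,\varphi_1).
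\end{equation}
Each kernel has the form $f_0(a,b)K_0(s\rho)+f_1(a,b)\,s\rho K_1(s\rho)$, where $K_0$ and $K_1$ are modified Bessel functions and the coefficients are as follows (subscripts on $\rho$ denote derivatives):
\[
\renewcommand{\arraystretch}{1.6}
\begin{array}{c|ccccccc}
&D&P_1&Q_1&P_2&Q_2&P_3&Q_3\\ \hline
\pi f_0&0&-\nu(a)\cdot\nu(b)&0&1&-\frac14(\rho\rho_a)_a&0&-\frac14\rho\rho_a\\
\pi f_1&\frac{\nu(a)\cdot(X(b)-X(a))}{\rho^2}&0&\frac14&0&\frac14\rho_a^2&-\frac{\rho_a+\rho_b}{\rho}&0
\end{array}
\]
These coefficients are holomorphic in $\mathscr{U}$, independent of $s$, and unchanged if $\rho$ is replaced by $-\rho$. In the Bessel factors, the sign of $\rho$ is always chosen so that $\Re(s\rho)>0$. We regard $\varphi_1,\ldots,\varphi_n$ as the vertices of a closed polygon with one kernel on each side. Its perimeter $L$ is the sum of the $n$ values of $\rho$.

For $\Re z>0$ we have
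\begin{equation}\label{bessel}
|K_0(z)|+|zK_1(z)|\le C\big(|z|^{-\frac14}+|z|^{\frac12}\big)e^{-\Re z},
\end{equation}
and both $K_0(z)$ and $K_1(z)$ equal $\sqrt{\pi/(2z)}\,e^{-z}(1+\Oh(1/z))$ for large $z$. For any fixed $c>0$, put $k_s(x)=(|sx|^{-1/4}+|sx|^{1/2})e^{-c|sx|}$. Then $\|k_s\|_1$ and $\|k_s\|_2^2$ are $\Oh(1/|s|)$, so the convolution powers satisfy
\begin{equation}\label{conv}
\sup k_s^{*m}\le(C/|s|)^{m-1}\qquad(m\ge2).
\end{equation}

A \emph{family of arcs} is a smooth map $T:\mathbb{R}\times[-1,1]\to\mathbb{C}$ such that $T(\theta+2\pi,x)=T(\theta,x)+2\pi$ and all pairs $(T(\theta,x),T(\theta,x'))$ lie in $\mathscr{U}$. It is \emph{admissible} for the direction $\vartheta=\arg s$ if
\[
\Re\left(e^{i\vartheta}\rho(T(\theta,x),T(\theta,x'))\right)\ge c(x'-x)\qquad\text{for all }\theta\text{ and }x<x' .
\]
This is an open condition on $\vartheta$. For $0<\xi\le1$, let $a=T(\theta,-\xi)$ and $b=T(\theta,\xi)$, and define
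\[
\Phi_n(\theta,\xi)=\sum_{i\ne j}\int W_n\big|_{\varphi_i=a,\,\varphi_j=b}\prod_{k\ne i,j}d\varphi_k,\qquad\Phi=\sum_{n=2}^\infty\Phi_n ,
\]
where each $\varphi_k$ runs from $a$ to $b$ along the arc $T(\theta,\cdot)$. Thus $\Phi$ collects the polygons whose extreme vertices are $a$ and $b$. Finally, put
\[
F_T(s)=\int_0^1\!\int_0^{2\pi}\Phi(\theta,\xi)\frac{\partial(a,b)}{\partial(\theta,\xi)}\,d\theta\,d\xi .
\]
Write $\varphi_k=T(\theta,x_k)$. For fixed $\theta$, the integration is over configurations $(x_1,\ldots,x_n)$ modulo translation. Hence the $n$th term of $F_T$ is at most $C^nk_s^{*n}(0)$ in modulus. By \eqref{conv}, $F_T$ is holomorphic and $\Oh(1/s)$ for large $s$ in any closed sector of admissible directions.

Call a real polygon \emph{wide} if its vertices do not lie in an open parameter interval of length $\pi$. For the family
\[
T_0(\theta,x)=\theta+\tfrac\pi2x,
\]
the difference $g-F_{T_0}$ is exactly the contribution of the wide polygons to \eqref{poly}. These have $L\ge c$, so \eqref{bessel} and \eqref{conv} give
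\begin{equation}\label{wide0}
g(s)-F_{T_0}(s)=\Oh(e^{-c|s|})\qquad\left(|\arg s|\le\tfrac\pi8\right).
\end{equation}

\begin{lemma}\label{hom}
Let $T^q$, $0\le q\le1$, be a smooth homotopy of families, uniformly admissible for $\vartheta=\arg s$. With $a=T^q(\theta,-1)$, $b=T^q(\theta,1)$ and $\Phi$ formed from $T^q$, we have for large $|s|$
\begin{equation}\label{flux}
F_{T^1}(s)-F_{T^0}(s)=\int_0^1\!\int_0^{2\pi}\Phi(\theta,1)\frac{\partial(a,b)}{\partial(\theta,q)}\,d\theta\,dq ,
\end{equation}
and this holds for each $n$ separately. If all polygons on the right-hand side satisfy $\Re(e^{i\vartheta}L)\ge\gamma'>0$, then \eqref{flux} is $\Oh(e^{-\gamma|s|})$ for every $0<\gamma<\gamma'$. Such a $\gamma'$ always exists.
\end{lemma}

\begin{proof}
Fix $n$ and an ordering of the $x_k$. Restrict to configurations in which consecutive points are at least $\epsilon$ apart, and let $0\le q\le1$. Near the image of this set, $W_n\,d\varphi_1\wedge\cdots\wedge d\varphi_n$ is a holomorphic form of top degree. It is therefore closed, and we apply Stokes' theorem.

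On a face $x_k-x_m=\epsilon$, the differential of $\varphi_k-\varphi_m$ along the face is $\Oh(\epsilon)$, while $W_n=\Oh(|\log\epsilon|^n)$. These faces contribute nothing as $\epsilon\to0$. The faces $\theta=0$ and $\theta=2\pi$ cancel. The faces $q=0$, $q=1$ and $\xi=1$ give \eqref{flux}.

A polygon on the face $\xi=1$ consists of two chains from $x=-1$ to $x=1$. Hence admissibility gives $\Re(e^{i\vartheta}L)\ge4c$. For the estimate, use
\[
|e^{-sL}|\le e^{-\gamma|s|}|e^{-sL}|^{1-\gamma/\gamma'}
\]
and bound a chain of $m$ sides by $C^mk_s^{*m}(2)$. By \eqref{conv} and the boundedness of $k_s(2)$, we obtain $|\Phi_n(\theta,1)|\le C^n|s|^{2-n}e^{-\gamma|s|}$.
\end{proof}

Two families are \emph{homotopic} for $\vartheta$ if they are joined by finitely many such homotopies. The next lemma is the standard Cauchy--Heine argument (see \cite{Balser}).

\begin{lemma}\label{heine}
Let finitely many rays divide $|s|\ge s_0$ into sectors, with $s_0$ large. On each sector let $F=F_T$, where $T$ is admissible on its closure. Suppose that the families on the two sides of each ray are homotopic for the direction of that ray. Suppose also that, for some $|\vartheta|<\frac\pi8$ interior to a sector, the family of that sector is homotopic to $T_0$.

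Let $\mathscr{C}$ consist of the anti-clockwise circle $|u|=s_0$ and the outward rays. Put $J=F$ on the circle. On a ray, let $J$ be the value of $F$ on the clockwise side minus its value on the other side. Then $J(u)=\Oh(e^{-\gamma|u|})$ for some $\gamma>0$, formula \eqref{res} holds, and inside the sectors
\begin{equation}\label{rem}
F(s)-\sum_{r=1}^{N-1}\frac{c_r}{s^r}=\frac1{2\pi i}\int_{\mathscr{C}}\left(\frac us\right)^{N-1}\frac{J(u)}{s-u}\,du\qquad(N\ge1).
\end{equation}
\end{lemma}

\begin{proof}
The bound on $J$ follows from Lemma \ref{hom}. Since $F=\Oh(1/s)$, adding Cauchy's formulas for the sectors gives \eqref{rem} with $N=1$. Expanding $1/(s-u)$ in a finite geometric series gives \eqref{rem} for all $N$, with the integrals \eqref{res} in place of the $c_r$. These integrals are therefore the asymptotic coefficients of $F$ in the direction $\vartheta$. In that direction $g-F$ is exponentially small, by \eqref{wide0} and Lemma \ref{hom}. Hence they equal the $c_r$.
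\end{proof}

\subsection{Case (i): an arbitrary analytic boundary}\label{casei}
Let $S_\zeta(\theta,x)=\theta+\zeta x$. For this family,
\[
\rho=v(\theta)\zeta(x'-x)(1+\Oh(\zeta)).
\]
So if $|\zeta|=\epsilon$ is small, $S_\zeta$ is admissible whenever $|\arg(\zeta s)|\le\frac\pi3$. Take the rays $\arg s=\pm\frac\pi4,\pm\frac{3\pi}4$, and use $\zeta=\epsilon i^{-k}$ in the sector bisected by the direction of $i^k$. Rotating $\zeta$ provides the homotopies on the rays. Increasing $\zeta$ from $\epsilon$ to $\frac\pi2$ joins $S_\epsilon$ to $T_0$ for $\vartheta=0$. Lemma \ref{heine} now gives the first part of Theorem \ref{thm1}.

\subsection{Case (ii): ovals}
Put $\nn=(\cos\varphi,\sin\varphi)$ and $\tg=\nn'$. We use the parametrisation $X=h\nn+h'\tg$, for which
\begin{equation}\label{frame}
X'=v\tg,\qquad\nu=v\nn,\qquad X(\varphi)-X(\varphi-\pi)=w\nn+w'\tg .
\end{equation}
We write $v_\pm=v(\theta\pm\frac\pi2)$. When no argument is shown, $w$, $w'$, $\Lambda$, $\nn$ and $\tg$ are evaluated at $\theta+\frac\pi2$. We also put $\|T\|=\sup(|T|+|\partial_xT|)$.

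We first evaluate the contribution of the saddles of length $\ell$. Afterwards we show that no other saddle is met in the half-plane $\Re s>0$.

\begin{lemma}\label{chain}
Consider a chain with real vertices $X(\varphi_0),\ldots,X(\varphi_m)$, where $|\varphi_m-\varphi_0-\pi|\le1$. Its length exceeds $|X(\varphi_m)-X(\varphi_0)|$ by at least $c\sigma$, where $\sigma$ is the total length of all sides except a longest one.
\end{lemma}

\begin{proof}
Let $Y$ be the excess. Since $\sigma\le Y+\operatorname{diam}\Omega$, we may assume that $Y$ is smaller than any fixed constant. Then all vertices lie near the chord from $X(\varphi_0)$ to $X(\varphi_m)$. By strict convexity, they lie near its ends. The number of sides joining the two clusters is odd, and it must be $1$ because $Y$ is small. The other sides are nearly tangent to $\partial\Omega$ at an end of the chord, so their angles with the chord are bounded away from $0$. Projection onto the chord gives $Y\ge c\sigma$.
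\end{proof}

\begin{lemma}\label{ampl}
There are $\delta_0>0$ and $0<\vartheta_0<\frac\pi8$ such that the following holds uniformly for $\|T-T_0\|\le\delta_0$ and large $s$ with $|\arg s|\le\vartheta_0$. The family $T$ is admissible. Let $a=T(\theta,-1)$, $b=T(\theta,1)$ and $\omega=|w'|+|a-\theta+\frac\pi2|+|b-\theta-\frac\pi2|$. Then
\begin{gather*}
e^{2s\rho(a,b)}\Phi_n(\theta,1)=\frac{v_-v_+}{4\pi}+\Oh\left(\omega+|s|^{-1}\right)\qquad(n=2,3),\\
\sum_{n\ge4}\big|e^{2s\rho(a,b)}\Phi_n(\theta,1)\big|=\Oh\left(|s|^{-1}\right).
\end{gather*}
\end{lemma}

\begin{proof}
As a function of $(x,x')$, the difference between the values of $\rho$ for $T$ and for $T_0$ vanishes on the diagonal and has gradient $\Oh(\delta_0)$. This gives admissibility.

A polygon counted in $\Phi_n(\theta,1)$ consists of two chains from $a$ to $b$. In each chain, call \emph{main} the side that is longest for $T_0$, and let $\sigma$ be the total $x$-length of the other sides. These sides cover the part of $[-1,1]$ omitted by the main side, whose ends are therefore within $\sigma$ of $\mp1$. For $T_0$, the excess of the chain over the chord lies between $c\sigma$ and $C\sigma$, by Lemma \ref{chain}. Passing to $T$ changes the excess by $\Oh(\delta_0\sigma)$. Let $\sigma$ now denote the total for both chains. For small $\delta_0$ and $\vartheta_0$, it follows that
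\[
\Re(sL)\ge2\Re(s\rho(a,b))+c|s|\sigma .
\]

A main side has $x$-length at least $c/n$. Apart from its exponential factor, its kernel is thus $\Oh(n^{1/4}|s|^{1/2})$. Removing the two main sides leaves one path through $a$ and one through $b$. Integrating along these paths, each of their $n-2$ sides yields a factor $\Oh(1/|s|)$. There are at most $n^4$ choices of $i$, $j$ and the main sides. Therefore
\[
\big|e^{2s\rho(a,b)}\Phi_n(\theta,1)\big|\le C^n|s|^{3-n},
\]
which proves the last assertion. For $n=2$ the bound improves to $\Oh(1)$, since each product $P_jQ_j$ has a factor with $f_1=0$.

It remains to treat $n=2,3$, and we may now assume that $\omega$ and $\sigma$ are small. By \eqref{frame}, $\rho_a$ and $\rho_b$ are $\Oh(\omega+\sigma)$ on a main side. Hence $f_1=\Oh(\omega+\sigma)$ there, for every kernel except $D$ and $Q_1$.

For $n=2$, the products $P_2Q_2$ and $P_3Q_3$ are consequently absorbed by the error term. Within the same error,
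\[
P_1Q_1=\frac{v_-v_+}{4\pi^2}\,s\rho K_0(s\rho)K_1(s\rho)=\frac{v_-v_+}{8\pi}e^{-2s\rho},
\]
and there are two choices of $(i,j)$.

For $n=3$, a factor $\sigma$ in the integrand produces a factor $\Oh(1/|s|)$ in the integral. So we need only consider the polygons whose main sides carry $D$ and $Q_1$. Suppose that $\varphi_1=a$, that one of $\varphi_2,\varphi_3$ equals $b$, and that the other is a point $\varphi$ near $b$. Then
\[
\rho(a,\varphi)=\rho(a,b)+\Oh(\sigma(\omega+\sigma)),\qquad\rho(\varphi,b)=v_+(b-\varphi)(1+\Oh(\omega+\sigma)).
\]
Replace these lengths and the coefficients by their leading terms, and use the large-argument form of $K_1$. After division by $e^{-2s\rho(a,b)}$, the error in the integrand is $\Oh((\omega+\sigma+|s|^{-1})|s|k_s(\sigma))$. Its integral is $\Oh(\omega+|s|^{-1})$. The leading term is
\[
\left(-\frac{v_-s}{8\pi}\right)\left(-\frac{v_+^2}{\pi}\right)\int K_0\left(sv_+(b-\varphi)\right)d\varphi=\frac{v_-v_+}{16\pi}+\Oh(e^{-c|s|}),
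\]
because $\int_0^{+\infty}K_0(z)dz=\frac\pi2$. There are two such configurations with $\varphi_1=a$, and two symmetric ones with $\varphi_1=b$.
\end{proof}

Let $F^\flat_T$ be defined like $F_T$, but with $(-1)^{n-1}\Phi_n$ in place of $\Phi_n$. It will be needed in Section \ref{sec4}.

\begin{lemma}\label{saddle}
Let $\delta>0$ be sufficiently small, and fix a sign $\pm$. Suppose that $\|T-T_0\|\le\delta^{1/2}$, and that $T(\theta,-1)$ and $T(\theta,1)$ are within $\delta^{5/4}$ of $\theta-\frac\pi2\mp i\delta/v_-$ and $\theta+\frac\pi2\pm i\delta/v_+$, respectively. Then, as $s\to\infty$ in $|\arg s|\le\vartheta_0$,
\[
F_T(s)-F_{T_0}(s)\sim\pm iAs^{-\mu}e^{-\ell s},\qquad F^\flat_T(s)-F^\flat_{T_0}(s)=\Oh\big(s^{-\mu-\frac12}e^{-\ell s}\big).
\]
\end{lemma}

\begin{proof}
We take the upper sign, the other case being its complex conjugate. Consider the families $V_z=T_0+z\sin(\frac\pi2x)/v(T_0)$. Their ends are $a=\theta-\frac\pi2-z/v_-$ and $b=\theta+\frac\pi2+z/v_+$. Put $\chi=1/v_-+1/v_+$. By \eqref{frame} and Taylor's formula,
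\[
X(b)-X(a)=\left(w-\tfrac12\chi z^2+\Oh(z^3)\right)\nn+\left(w'+\Oh(z^2)\right)\tg .
\]
Let $z=iy$ with $0\le y\le\delta$, and put $H=\Lambda-\frac\ell2+\frac12\chi y^2$. Since $\Lambda\ge w+cw'^2$, we have $H\ge c(w'^2+y^2)$. Moreover,
\[
\rho(a,b)=\tfrac\ell2+H+\Oh\left(y^2(y+|w'|)\right)=\tfrac\ell2+H(1+\Oh(y)),\qquad\frac{\partial(a,b)}{\partial(\theta,y)}=i\chi+\Oh(y),
\]
and $\omega=\Oh(\sqrt H)$. Lemmas \ref{hom} and \ref{ampl} therefore give
\begin{multline*}
e^{\ell s}\left(F_{V_{i\delta}}-F_{T_0}\right)=\frac i{2\pi}\int_0^\delta\!\int_0^{2\pi}v_-v_+\chi e^{-2sH}d\theta\,dy\\
+\Oh\left(\int_0^\delta\!\int_0^{2\pi}\big(H^{\frac12}+|s|H^{\frac32}+|s|^{-1}\big)e^{-c|s|H}d\theta\,dy\right).
\end{multline*}
Evaluating the Gaussian integral in $y$ and using \eqref{Amu}, we find that the first term is asymptotic to $iAs^{-\mu}$. In the same way, $\iint e^{-c|s|H}=\Oh(|s|^{-\mu})$ for every $c>0$, so the second term is $\Oh(|s|^{-\mu-1/2})$. For $F^\flat$, the leading terms of $\Phi_2$ and $\Phi_3$ cancel and only the error term remains.

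Finally, join $V_{i\delta}$ to $T$ linearly. Along this homotopy $\rho(a,b)$ changes by
\[
\Oh\big(\delta^{\frac54}(|w'|+\delta)\big)=\Oh\big(\delta^{\frac14}H\big),
\]
where $H$ is taken at $y=\delta$ and the implied constant is independent of $\delta$. By Lemmas \ref{hom} and \ref{ampl}, both $F$ and $F^\flat$ change by $\Oh(e^{-\ell s-c\delta^2|s|})$.
\end{proof}

The next lemma is the key step. On an arc whose normals lie in an open half-circle, there is a motion along the curve that lengthens every chord. We run this motion in imaginary time, in the spirit of complex scaling \cite{AC}. The same condition on the normals underlies the description of shortest billiard orbits in \cite{Bezdek}.

\begin{lemma}\label{expand}
Let $\beta=\frac\pi2-\delta^{3/2}$. If $\delta>0$ is sufficiently small, the family
\[
T_+(\theta,x)=\theta+\beta x+\frac{i\delta\sin(\beta x)}{v(\theta+\beta x)}
\]
is admissible for all $-\frac\pi2\le\vartheta\le0$.
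\end{lemma}

\begin{proof}
Keep $\beta$ fixed and replace $i\delta$ by a variable $z$. Let $\varphi=\theta+\beta x$ and $\varphi'=\theta+\beta x'$, with $x<x'$. At $z=0$, the point $X(\varphi)$ moves with velocity
\[
\sin(\varphi-\theta)\tg(\varphi)=\cos(\varphi-\theta)\nn(\varphi)-\nn(\theta).
\]
The last term is a translation and does not affect the chord. Hence, at $z=0$,
\[
\rho\,\partial_z\rho=\cos(\varphi-\theta)\,\nn(\varphi)\cdot\left(X(\varphi)-X(\varphi')\right)+\cos(\varphi'-\theta)\,\nn(\varphi')\cdot\left(X(\varphi')-X(\varphi)\right).
\]
Both cosines are at least $\sin(\delta^{3/2})$. Both scalar products are at least $c(x'-x)^2$, because the curvature is positive. Thus $\partial_z\rho\ge c\delta^{3/2}(x'-x)$.

The quotient $\rho/(x'-x)$ is holomorphic and bounded in a disc about $z=0$, uniformly in $\theta$, $x$, $x'$ and $\delta$. It is real for real $z$. At $z=i\delta$ we therefore have
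\[
\Im\rho\ge\big(c\delta^{\frac52}-C\delta^3\big)(x'-x),\qquad\Re\rho\ge c(x'-x),
\]
and the lemma follows.
\end{proof}

We now apply Lemma \ref{heine} to the four quadrants. In the fourth quadrant we use $T_+$, and in the third $S_\zeta$ with $\zeta=\epsilon e^{3\pi i/4}$. In the upper half-plane we use the complex conjugate families. On the negative real axis, the required homotopy is a rotation of $\zeta$.

For $\vartheta=-\frac\pi2$, admissibility means that $\Im\rho\ge c(x'-x)$. The families $T_+(\theta,qx)$, $\epsilon\le q\le1$, have this property. Note that $T_+(\theta,0)=\theta$ and $\Im\partial_xT_+(\theta,0)>0$. So, for small $\epsilon$, every convex combination $T$ of $T_+(\theta,\epsilon x)$ and $S_{i\epsilon}$ satisfies
\[
\Im\partial_xT\ge c\epsilon,\qquad|\partial_xT|\le C\epsilon,\qquad\rho=v(\theta)\left(T(\theta,x')-T(\theta,x)\right)(1+\Oh(\epsilon)).
\]
These combinations are therefore admissible. A rotation of $\zeta$ from $i\epsilon$ to $\epsilon e^{3\pi i/4}$ completes the homotopy. The direction $\vartheta=\frac\pi2$ is symmetric.

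By Lemma \ref{ampl}, $T_+$ is homotopic to $T_0$ for small $|\vartheta|$. This proves \eqref{res} with the rays along the axes. For small $\delta$, the families $T_+$ and $\overline{T_+}$ satisfy the hypotheses of Lemma \ref{saddle} with the upper and the lower sign, respectively. Since $J=F_{T_+}-F_{\overline{T_+}}$ on the positive axis, \eqref{jump} follows. The proof of Theorem \ref{thm1} is complete.

\section{The Borel transform and error bounds for the Weyl series}\label{sec3}

\subsection{Proof of Theorem \ref{thm2}}
By \eqref{res}, for small $|\tau|$,
\[
B(\tau)=\frac1{2\pi i}\int_{\mathscr{C}}J(u)e^{u\tau}du=B_1(\tau)+B_2(\tau),
\]
where $B_1$ is the integral over $[s_0,+\infty)$. The rest of $\mathscr{C}$ consists of a circle and of rays on the imaginary and negative real axes. Hence $B_2$ is holomorphic in the half-strip $\Re\tau>-\gamma$, $|\Im\tau|<\gamma$. By \eqref{jump}, $B_1$ is holomorphic for $\Re\tau<\ell$. Since $\mu\le1$,
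\[
B_1(\tau)\sim\frac A\pi\int_{s_0}^{+\infty}u^{-\mu}e^{-(\ell-\tau)u}du\qquad\text{as }\tau\to\ell-0 .
\]
This proves \eqref{blow}. The radius of convergence of $B$ is thus positive and at most $\ell$. If the $c_r$ are eventually of one sign, Pringsheim's theorem shows that it equals $\ell$.

Suppose that $\ell$ is the only singularity of $B$ in $|\tau|\le\ell$. Then $B_2=B-B_1$ is holomorphic in a neighbourhood of this closed disc, including the point $\ell$. Hence, for some $\ell'>\ell$,
\[
c_r=\frac1{2\pi i}\int_{s_0}^{+\infty}J(u)u^{r-1}du+\Oh\left(\Gamma(r)/\ell'^{\,r}\right),
\]
and \eqref{late} follows from \eqref{jump}.

\subsection{Proof of Theorem \ref{thm3}}
We use the contour of Subsection \ref{casei}. The bound for $c_N$ is immediate from \eqref{res}. For $s\ge2s_0$ we have $|s-u|\ge cs$ on $\mathscr{C}$, so the right-hand side of \eqref{rem} is at most $C^NN!s^{-N}$ in modulus. Also $|g(s)-F(s)|\le Ce^{-cs}\le CN!(cs)^{-N}$. This gives the bound for $R_N$.

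For the last assertion we use a potential-theoretic dichotomy of the kind employed by P\'erez-Marco \cite{PM}. Up to similarity, the boundary of $f(z\mathbb{D})$ is the curve $(f(ze^{i\varphi})-f(0))/z$, which is a circle when $z=0$. Since $f$ extends conformally beyond the unit circle, the two Cartesian coordinates of this curve extend holomorphically in $z$ to a connected complex neighbourhood $V$ of $[0,1]$.

If $V$ is thin enough, $\arg v$ is small, and the construction of Subsection \ref{casei} works uniformly for $z\in V$ with one contour $\mathscr{C}$. Thus \eqref{res} defines holomorphic functions $c_r(z)$ on $V$ with $|c_r(z)|\le C^rr!$. The functions $U_r=r^{-1}\log(|c_r|/r!)$ are subharmonic and uniformly bounded above.

By the Brelot--Cartan theorem \cite[Section 3.4]{Ransford}, the upper semicontinuous regularisation $U^*$ of $U=\limsup U_r$ is subharmonic and equals $U$ outside a set of capacity zero. Theorem \ref{thm2} gives $U^*(0)\ge U(0)>-\infty$. Hence the set where $U^*=-\infty$ also has capacity zero, and the theorem follows.

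\section{Late coefficients for domains near the disc}\label{sec4}

Let $\Omega$ be as in Theorem \ref{thm4}. For small $\varepsilon$ we may take $\mathscr{U}=\{|\Im a|,|\Im b|<\frac74,\ |b-a|<5\}$. In this set,
\begin{equation}\label{near}
\rho(a,b)=2\sin\left(\frac{b-a}2\right)(1+\Oh(\varepsilon)),\qquad v(a)=1+\Oh(\varepsilon).
\end{equation}
The constants in Lemmas \ref{chain} and \ref{ampl}, and the smallness required of $\delta$ in Lemma \ref{saddle}, are uniform over these domains. We first fix a small $\delta$ and then choose $\varepsilon\le\delta$.

Write $Z_\psi=S_\zeta$ for $\zeta=\frac\pi2e^{i\psi}$. On the unit circle, a side for this family has length $2\sin(e^{i\psi}y)$, where $y=\frac\pi4|x'-x|\le\frac\pi2$. Since $\sin^2k\psi\le k^2\sin^2\psi$,
\begin{align*}
\Re\left(e^{-i\psi}\sin(e^{i\psi}y)\right)-\sin y&=2\sum_{k=1}^\infty(-1)^{k+1}\frac{y^{2k+1}\sin^2k\psi}{(2k+1)!}\\
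&\ge2y^3\sin^2\psi\bigg(\frac16-\sum_{k=2,4,\ldots}\frac{k^2(\pi/2)^{2k-2}}{(2k+1)!}\bigg)\ge\frac{y^3\sin^2\psi}7 .
\end{align*}
Here we used that the last sum is less than $0.084$. In particular, $Z_\psi$ is admissible for $\vartheta=-\psi$.

A chain from $x=-1$ to $x=1$ has $\sum y\ge\frac\pi2$, and hence $\sum\sin y\ge1$. Either one of its sides has $y\ge\frac\pi4$, or $\sum\sin y\ge\sqrt2$. Adding the two chains, we see that on the unit circle every polygon through both ends of the arc satisfies
\begin{equation}\label{margin}
\Re(e^{-i\psi}L)\ge4+\tfrac14\sin^2\psi .
\end{equation}

Define the small angle $\psi_0<\vartheta_0$ by $\frac\pi2\sin\psi_0=\delta$, and put $\eta=\frac1{16}\sin^2\psi_0$. Each side on the circle satisfies $|\rho|\le C\Re(e^{-i\psi}\rho)$. So, by \eqref{near}, passing to $\Omega$ and to a direction $\vartheta$ multiplies $\Re(e^{-i\psi}\rho)$ by $1+\Oh(\varepsilon+|\vartheta+\psi|)$. If $\varepsilon$ and $|\vartheta+\psi|$ are small enough and $\psi_0\le\psi\le\pi-\psi_0$, then $Z_\psi$ remains admissible, and \eqref{margin} gives $\Re(e^{i\vartheta}L)\ge4+3\eta$. We may also assume that $\ell<4+\eta$.

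Choose a sufficiently fine partition $\psi_0<\psi_1<\cdots<\psi_M=\pi-\psi_0$. The rays $\arg s=-\psi_1,\ldots,-\psi_M$ divide the lower half-plane into $M+1$ sectors. In these we use, in clockwise order, the families $Z_{\psi_0},\ldots,Z_{\psi_M}$. In the upper half-plane we use their conjugates. Admissibility next to the real axis follows from Lemma \ref{ampl} and the identity $S_{-\zeta}(\theta,x)=S_\zeta(\theta,-x)$. The same two facts provide the homotopies on the real axis and the homotopy to $T_0$. Thus Lemma \ref{heine} applies, and there are three kinds of jumps.

On the non-real rays, Lemma \ref{hom} gives
\begin{equation}\label{J1}
J(u)=\Oh\big(e^{-(4+2\eta)|u|}\big).
\end{equation}

The ends of $Z_{\pm\psi_0}$ are within $\Oh(\delta^2)$ of the points specified in Lemma \ref{saddle}. Hence the jump on the positive axis satisfies
\begin{equation}\label{J2}
J(u)=F_{Z_{\psi_0}}(u)-F_{Z_{-\psi_0}}(u)\sim2iAu^{-\mu}e^{-\ell u},
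\end{equation}
and this holds uniformly for $|\arg u|\le\vartheta_0$.

For the negative axis, observe that replacing $(\zeta,s)$ by $(-\zeta,-s)$ reverses each arc and leaves each kernel unchanged. It changes the sign of the $n-2$ inner integrations and of the Jacobian. Therefore $F_{S_{-\zeta}}(-s)=F^\flat_{S_\zeta}(s)$, and the second estimate of Lemma \ref{saddle} gives
\begin{equation}\label{J3}
J(-u)=\Oh\big(u^{-\mu-\frac12}e^{-\ell u}\big)\qquad\text{as }u\to+\infty .
\end{equation}

Inserting \eqref{J1}--\eqref{J3} into \eqref{res}, we obtain
\[
c_r=\frac A\pi\frac{\Gamma(r-\mu)}{\ell^{r-\mu}}(1+o(1))+\Oh\left(\frac{\Gamma\left(r-\mu-\frac12\right)}{\ell^r}+\frac{\Gamma(r)}{(4+2\eta)^r}+s_0^r\right).
\]
This proves \eqref{late} under the hypotheses of Theorem \ref{thm4}.

\section{The remainder across the Stokes line}\label{sec5}

We keep the notation of Section \ref{sec4}. First we sharpen \eqref{wide0}.

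\begin{lemma}\label{wide}
If $\varepsilon$ is sufficiently small, then $g(s)-F_{T_0}(s)=\Oh(s^{-\mu-1/2}e^{-\ell s})$ as $s\to\infty$ in $|\arg s|\le\frac\pi8$.
\end{lemma}

\begin{proof}
We must estimate the contribution of the wide polygons. Those with $n=2$ form a null set. Fix a small $\eta'>0$, and take $\varepsilon$ small compared with $\eta'$. As in Lemma \ref{hom}, the polygons with $L\ge4+\eta'$ contribute $\Oh(e^{-(4+\eta'/2)\Re s})$, which is negligible.

Now let a wide polygon have $L<4+\eta'$. Three of the points $e^{i\varphi_k}$ span a triangle, possibly degenerate, that contains $0$. Its angles $\alpha_j$ are at most $\frac\pi2$, and its perimeter is $2\sum\sin\alpha_j\ge4$, with equality only for a doubled diameter. By \eqref{near} and compactness, two of the parameters $\varphi_k$ differ by nearly $\pi$.

Apply Lemma \ref{chain} to the two chains joining these vertices. It shows that the polygon has two main sides, and that the other sides have a small total parameter length $\sigma$. The vertices lie in two intervals $I$ and $I'$ of total length at most $\sigma$. As the polygon is wide, there is a $\varphi\in I$ with $\varphi+\pi\in I'$.

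Choose vertices $a\in I$ and $b\in I'$, so that $|b-a-\pi|\le\sigma$. By \eqref{near}, the gradient of $\rho$ is small on $I\times I'$, and $\Lambda'$ is small. Each main side therefore has length at least $\Lambda(\varphi)-\frac\sigma{16}\ge\Lambda(a)-\frac\sigma8$. The other sides have total length at least $\frac34\sigma$. Hence
\[
L\ge2\Lambda(a)+\tfrac14\sigma+\tfrac14|b-a-\pi| .
\]
Apart from their exponential factors, the main sides contribute $\Oh(|s|)$. The integrations over $b$ and over the $n-2$ remaining vertices each give $\Oh(1/|s|)$. The total is at most
\[
\sum_{n=3}^\infty C^n|s|^{2-n}\int_0^{2\pi}e^{-2\Lambda(a)\Re s}da=\Oh\big(s^{-\mu-\frac12}e^{-\ell s}\big),
\]
by \eqref{Amu}.
\end{proof}

Let $|\vartheta|\le K|s|^{-1/2}$ and $N=\ell|s|+\Oh(1)$, where $K$ is fixed. Then $|e^{-\ell s}|$ is comparable with $e^{-\ell|s|}$. In the construction of Section \ref{sec4}, move the positive ray to $\arg u=(K+1)|s|^{-1/2}$. Lemma \ref{heine} still applies, and now $F(s)=F_{Z_{\psi_0}}(s)$. By Lemmas \ref{saddle} and \ref{wide},
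\begin{equation}\label{half}
g(s)-F(s)=-iAs^{-\mu}e^{-\ell s}(1+o(1)).
\end{equation}

It remains to evaluate \eqref{rem}. On the circle and on the rays that were not moved, $|s-u|\ge c|s|$. By \eqref{J1}, \eqref{J3} and Stirling's formula, these parts contribute $\Oh(|s|^{-\mu-1}e^{-\ell|s|})$.

On the moved ray, put $u=|s|\exp(\xi/\sqrt{|s|})$ with $\Im\xi=K+1$, and let $\xi_0=i\vartheta\sqrt{|s|}$. For bounded $\xi$, formula \eqref{J2} gives
\[
\frac{J(u)}{2iAs^{-\mu}e^{-\ell s}}\left(\frac us\right)^{N-1}\frac{du}{s-u}=\left(\frac{e^{-\frac\ell2(\xi^2-\xi_0^2)}}{\xi_0-\xi}+o(1)\right)d\xi .
\]
On the whole ray, with $p=\Re\xi/\sqrt{|s|}$, the coefficient of $d\xi$ on the left is at most
\[
\exp\left(-\ell|s|(e^p-1-p)+\Oh(1+|p|+e^p)\right)\le Ce^{-c|\Re\xi|}
\]
in modulus. We may therefore use dominated convergence. By the integral representation of the error function \cite[7.7.E2]{NIST},
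\[
\frac1{2\pi i}\int_{\Im\xi=K+1}\frac{e^{-\frac\ell2(\xi^2-\xi_0^2)}}{\xi_0-\xi}\,d\xi=\frac12+\frac12\erf\left(\vartheta\sqrt{\tfrac12\ell|s|}\right).
\]
Consequently,
\[
F(s)-\sum_{r=1}^{N-1}\frac{c_r}{s^r}=iAs^{-\mu}e^{-\ell s}\left(1+\erf\left(\vartheta\sqrt{\tfrac12\ell|s|}\right)+o(1)\right).
\]
Adding \eqref{half} yields \eqref{stokes} and completes the proof of Theorem \ref{thm4}.

\appendix

\section{Computation of the kernels}\label{app}

We derive \eqref{poly} for large positive $s$. By \eqref{bessel} and \eqref{conv}, the series converges uniformly for large $s$ in $|\arg s|\le\frac\pi8$, so the formula extends to that sector by analytic continuation.

For $x,y\in\mathbb{R}^2$, put
\[
G(x,y)=\frac{K_0(s|x-y|)}{2\pi},\qquad E(x,y)=\frac{|x-y|K_1(s|x-y|)}{4\pi s},
\]
so that $(s^2-\Delta)E=G$. As an argument of these functions, a parameter $a$ stands for the point $X(a)$. We write $\partial_{\nu(a)}$ for $\nu(a)\cdot\nabla$ at that point, and we put $D(a,b)=2\partial_{\nu(a)}G(a,b)$.

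We use two classical facts about layer potentials (see \cite{CK,Kress}).
\begin{itemize}
\item For continuous $f$, the derivative $\partial_{\nu(a)}$ of $\int G(x,\varphi)f(\varphi)d\varphi$ equals $\frac12(Df+f)(a)$ from the inside and $\frac12(Df-f)(a)$ from the outside.
\item For $f\in C^{1,\alpha}$, the derivative $\partial_{\nu(a)}$ of $\int\partial_{\nu(\varphi)}G(x,\varphi)f(\varphi)d\varphi$ is given on either side by Maue's formula
\[
(\mathcal{T}f)(a)=\partial_a\int G(a,\varphi)f'(\varphi)d\varphi-s^2\int\nu(a)\cdot\nu(\varphi)G(a,\varphi)f(\varphi)d\varphi .
\]
\end{itemize}

Let $G_\Omega$ be the Dirichlet Green function of $s^2-\Delta$. Then $g(s)=\int_\Omega(G_\Omega-G)(y,y)dy$. Green's formula and the first fact give
\[
(G_\Omega-G)(x,y)=\int G(x,\varphi)\psi_y(\varphi)d\varphi,\qquad\psi_y(a)-(D\psi_y)(a)=2\partial_{\nu(a)}G(a,y),
\]
where $\psi_y(a)=\partial_{\nu(a)}G_\Omega(a,y)$. The operator $D$ has norm $\Oh(1/s)$ on $L^1$ and on $L^\infty$. Hence
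\[
g(s)=\sum_{m=0}^\infty\operatorname{Tr}(D^mM),\qquad M(a,b)=2\int_\Omega\partial_{\nu(a)}G(a,y)\,G(y,b)\,dy,
\]
where $\operatorname{Tr}$ denotes the integral of a continuous kernel over the diagonal.

For $x$ outside $\overline\Omega$, Green's formula also gives
\[
\int_\Omega G(x,y)G(y,b)dy=\int\left(\partial_{\nu(\varphi)}G(x,\varphi)\,E(\varphi,b)-G(x,\varphi)E'(\varphi,b)\right)d\varphi,
\]
where $E'(a,b)=\partial_{\nu(a)}E(a,b)$. The left-hand side is continuously differentiable in $x$ across $\partial\Omega$. Taking the normal derivative from the outside, we find that
\[
M=2\mathcal{T}E+E'-DE' .
\]
The kernel $E'$ is continuous and vanishes on the diagonal. The terms involving it therefore telescope to $\operatorname{Tr}E'=0$, and
\[
g(s)=2\sum_{m=0}^\infty\operatorname{Tr}(D^m\mathcal{T}E).
\]

The second derivative of $E(\cdot,b)$ has only a logarithmic singularity. In the first integral of Maue's formula we may thus take $\varphi-a$ as the variable and differentiate under the integral sign. This shows that $2\mathcal{T}E$ is the sum of the three operator products $P_jQ_j$, with
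\begin{gather*}
P_1=-2\,\nu(a)\cdot\nu(b)\,G,\qquad P_2=2G,\qquad P_3=2(\partial_a+\partial_b)G,\\
Q_1=s^2E,\qquad Q_2=\partial_a^2E,\qquad Q_3=\partial_aE .
\end{gather*}
This is \eqref{poly}. The table of coefficients follows from $K_0'(z)=-K_1(z)$ and $(zK_1(z))'=-zK_0(z)$. Its entries are holomorphic on the diagonal, because $\nu(a)\cdot(X(b)-X(a))$ vanishes there to second order and $\rho_a+\rho_b$ to first order.

\end{document}
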